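\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\def\bC{\mathbb{C}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\barM{\overline{\cM}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Nefness on the moduli space of stable curves is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of deciding whether a tautological class on $\barM_g$ has non-negative degree on every subvariety. For each sufficiently large $g$, we show that no algorithm can do this, even for subvarieties of a fixed codimension independent of $g$. In fact, every recursively enumerable set of integers is the set of non-nef members of a quadratic family of tautological classes. The subvarieties responsible are built from self-covers of a genus 1 curve.
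\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\barM_g$ denote the moduli space of stable curves of genus $g$. A class $\alpha\in A^k(\barM_g)$ is \textit{nef} if
\begin{equation*}
\int_Z\alpha\ge0
\end{equation*}
for every $k$-dimensional subvariety $Z\subset\barM_g$. Nef classes are thus the linear inequalities obeyed by the enumerative invariants of all complete families of stable curves. They form the dual of the pseudoeffective cone of $k$-cycles, see \cite{delv}.

Covers of genus 1 curves give infinitely many subvarieties on which such an inequality can be tested. Lian \cite{lian} computes the classes of the $d$-elliptic loci in genus 2 and 3, finds them to be the coefficients of a quasimodular form, and conjectures the same in all genera; see \cite{ggi,yao} for recent progress in cohomology. One might hope that the totality of effective classes is similarly well-behaved. A finite description is too much to ask, at least in the presence of marked points:

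\begin{thm}[Chen-Coskun \cite{cc14}]\label{cc_thm}
For $n\ge3$, the cone of effective divisors on $\barM_{1,n}$ has infinitely many extremal rays.
\end{thm}

Mullane \cite{mullane_div} showed that the pseudoeffective cone of divisors on $\barM_{g,n}$ is not rational polyhedral for $g,n\ge2$. Infinitely many extremal cycles of higher codimension were found by Chen-Coskun \cite{cc15} and Mullane \cite{mullane_cycles}. These results all require marked points, and they leave room for an explicit, if infinite, description of the cones.

In this paper, we rule out such a description, and do so without marked points. We prove:

\begin{thm}\label{undecidable}
For every sufficiently large $g$, there is no algorithm which, given a homogeneous polynomial with rational coefficients in the classes $\lambda,\delta_i,\kappa_j$ on $\barM_g$, decides whether it is nef.
\end{thm}

Note that $g$ is fixed here, so that the problem concerns a single cone in a finite-dimensional vector space. More precisely, we have the following.

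\begin{thm}\label{main_thm}
Let $\cS\subset\bZ$ be a recursively enumerable set. There is an integer $c_0$ such that, for every $c\ge c_0$ and every $g$ sufficiently large in terms of $c$, there are classes
\begin{equation*}
\alpha_0,\alpha_1,\alpha_2\in A^{3g-3-c}(\barM_g),
\end{equation*}
each a rational polynomial in $\lambda,\delta_i,\kappa_j$, with the following property. For all $d\in\bZ$,
\begin{equation*}
\alpha_0+d\alpha_1+d^2\alpha_2\text{ is nef}\quad\Longleftrightarrow\quad d\notin\cS.
\end{equation*}
\end{thm}

Theorem \ref{undecidable} follows upon taking $\cS$ to be non-recursive. The complement of $\cS$ is then not recursively enumerable, so the nef tautological classes cannot even be listed by an algorithm. In other words, any sound and mechanically checkable method of proving inequalities between tautological numbers must miss a true one.

The genus in Theorem \ref{main_thm} is enormous. We give two variants which apply in small genus.

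\begin{thm}\label{pointed_thm}
Let $\cS\subset\bZ$ be recursively enumerable. For all but finitely many pairs $(g,n)$ with $g\neq0,2$, there are tautological classes $\alpha_0,\alpha_1,\alpha_2$ of the same degree on $\barM_{g,n}$ such that, for $d\in\bZ$, the class $\alpha_0+d\alpha_1+d^2\alpha_2$ is nef if and only if $d\notin\cS$.
\end{thm}

\begin{thm}\label{semialg_thm}
For $g\ge15$, the pseudoeffective cone of codimension 7 cycles on $\barM_g$ is not semialgebraic.
\end{thm}

The proof of Theorem \ref{main_thm} has two steps. We first encode a Diophantine equation on $\barM_{1,N}$. An integer $a$ is represented by the locus where one marked point is the image of another under multiplication by $a$, a cover of degree $a^2$; on $\barM_{1,3}$, these loci are among the divisors of Theorem \ref{cc_thm}. The difficulty is that an arbitrary subvariety may behave numerically like an average of such loci, and an average can satisfy equations which have no integer solution. We use two copies of each variable. The Hodge index theorem shows that the two copies are nearly independent on any irreducible surface, and independent quantities which agree must be constant.

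We then remove the marked points by replacing them with tails of distinct genera. A class on $\barM_{1,N}$ is easily extended to $\barM_g$, but the extension has no reason to be nef. We let the tails vary in full moduli, multiply by a large power of $\lambda$, and correct by a polynomial in the $\kappa$ classes. A classification of dual graphs shows that the correction dominates every unwanted contribution from every stratum. The outcome, Theorem \ref{transfer}, is a general reduction of nefness questions in genus 1 to nefness questions on $\barM_g$.

Let us indicate the origin of the ingredients. The strategy of detecting integers at the vertices of a convex set and then appealing to Hilbert's tenth problem is due to Hatami-Norine \cite{hn}, in extremal graph theory. The divisors of Lemma \ref{farey} are familiar from the study of Seshadri constants on $E\times E$, see \cite{bs}. Passing between pointed and unpointed curves by attaching tails is standard for nef divisors \cite{keel,gkm}, and the idea of recording labels by sizes appears for divisors in work of Fedorchuk-Mellit \cite{fm}. For other undecidable problems in geometry, see \cite{poonen} on automorphisms and \cite{hs} on mixed volumes. In the positive direction, Yasuda \cite{yasuda} shows that the nef cone of divisors can be approximated algorithmically once the Picard number is known.

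Our methods have limits. They say nothing about the quasimodularity conjecture itself, nor about the nef and effective cones of \textit{divisors} on $\barM_g$. Moreover, the subvarieties that we construct lie in the boundary of $\barM_g$. We do not know whether Theorem \ref{undecidable} remains true when one tests only against families with smooth general fiber.

The paper is organized as follows. In \S\ref{prelim}, we recall what we need about boundary strata, the $\lambda$ and $\kappa$ classes, and Diophantine sets. In \S\ref{aux}, we prove some inequalities on configuration spaces of an elliptic curve, which are combined in \S\ref{genus1} to treat $\barM_{1,N}$. We pass to $\barM_g$ and prove Theorem \ref{main_thm} in \S\ref{unpointed}. Theorems \ref{pointed_thm} and \ref{semialg_thm} are deduced in \S\ref{variants}.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}\label{conventions}

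The ground field is $\bC$. A \textit{subvariety} of a moduli stack is an integral closed substack. Ampleness and base loci refer to the coarse spaces, which are projective. We allow real coefficients in numerical statements. We write $[N]=\{1,\ldots,N\}$.

We use the following standard facts without comment. The pullback of a nef class under a morphism of proper spaces is nef, and the converse holds if the morphism is surjective. The product of a nef class with a nef divisor class is nef, since a nef divisor is a limit of ample ones. In particular, if $H_i\pm D_i$ are nef divisor classes and $\dim Z=k$, then
\begin{equation}\label{domination}
|D_1\cdots D_k\cdot Z|\le H_1\cdots H_k\cdot Z,
\end{equation}
as one sees by expanding both sides in the classes $\frac12(H_i\pm D_i)$.

\subsection{Boundary strata}\label{strata}

For a stable graph $\Gamma$, let
\begin{equation*}
\xi_\Gamma:\barM_\Gamma=\prod_{v}\barM_{g_v,n_v}\to\barM_{g,n}
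\end{equation*}
be the gluing map, which is finite. The \textit{interior} of $\barM_\Gamma$ is $\prod_v\cM_{g_v,n_v}$. Any subvariety of $\barM_{g,n}$ is the image of a subvariety of $\barM_\Gamma$ meeting the interior, where $\Gamma$ is the dual graph at its generic point.

Let $\lambda$ be the first Chern class of the Hodge bundle. Let $\kappa_a=\pi_*(\psi_{n+1}^{a+1})$, where $\pi:\barM_{g,n+1}\to\barM_{g,n}$ is the universal curve. Let $D$ be the class of the substack of curves having a separating node of a given type. We then have, see \cite[Chapter XVII]{acg},
\begin{equation}\label{restriction}
\xi_\Gamma^*\lambda=\sum_v\lambda_v,\qquad \xi_\Gamma^*\kappa_a=\sum_v\kappa_{a,v},\qquad \xi_\Gamma^*D=\sum_vD_v,
\end{equation}
where the subscript $v$ indicates a class on the factor $\barM_{g_v,n_v}$. The class $D_v$ is the sum of those boundary divisors of $\barM_{g_v,n_v}$ whose new node has the given type, minus the sum of the $\psi$ classes at those half-edges at $v$ whose edge has the given type.

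\subsection{Positivity of $\lambda$ and $\kappa$ classes}\label{positivity}

The class $\lambda$ is nef, and $\int_{\barM_g}\lambda^{3g-3}>0$ for $g\ge2$. On $\barM_{g,n}$, it is pulled back from $\barM_g$ when $g\ge2$, pulled back from $\barM_{1,1}$ when $g=1$, and zero when $g=0$. Hence $\lambda^b\neq0$ requires $b\le3g-3$, $b\le1$, and $b=0$, respectively.

By \cite[Theorem 0.4]{keel}, the class $\psi_{n+1}$ on $\barM_{g,n+1}$ is nef and big, and every subvariety on which it fails to be big lies in the boundary. By Nakamaye's theorem (\cite{nakamaye}, and \cite{birkar} for singular varieties), the union of these subvarieties is the augmented base locus. There is therefore an ample $\bQ$-divisor $A$ such that the stable base locus of $\psi_{n+1}-A$ lies in the boundary.

For a partition $\nu=(\nu_1,\ldots,\nu_l)$, put $\kappa_\nu=\kappa_{\nu_1}\cdots\kappa_{\nu_l}$.

\begin{lem}\label{kappa_lemma}
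The classes $\kappa_\nu$ are nef. Moreover, fix a stable graph $\Gamma$, ample classes $H_v$ on the factors of $\barM_\Gamma$, and integers $k_v\ge0$. Let $\nu$ be the partition formed by the non-zero $k_v$. Then there is an $\epsilon>0$ such that
\begin{equation*}
\int_Z\xi_\Gamma^*\kappa_\nu\ge\epsilon\int_Z\prod_vH_v^{k_v}
\end{equation*}
for every subvariety $Z\subset\barM_\Gamma$ of dimension $\sum k_v$ which meets the interior.
\end{lem}

\begin{proof}
The integral of a product of $\kappa$ classes over a subvariety is the integral of a product of nef $\psi$ classes over a fiber product of universal curves, so it is non-negative. This gives the first claim. It also shows, by \eqref{restriction}, that
\begin{equation*}
\int_Z\xi_\Gamma^*\kappa_\nu\ge\int_{\cC}\prod_{k_v>0}\psi_v^{k_v+1}.
\end{equation*}
Here $\cC\to Z$ is the fiber product of the universal curves at the vertices with $k_v>0$, and $\psi_v$ is the class $\psi_{n_v+1}$ on $\barM_{g_v,n_v+1}$.

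The space $\cC$ is integral, and its generic point maps to the interior of each $\barM_{g_v,n_v+1}$. For $A_v$ chosen as above, $\psi_v-A_v$ is therefore effective on $\cC$. As the remaining factors are nef, replacing the factors $\psi_v$ by $A_v$ one at a time does not increase the integral. Finally, choose $\eta>0$ such that all $A_v-\eta H_v$ are nef. Then
\begin{equation*}
\int_\cC\prod_{k_v>0}A_v^{k_v+1}\ge\int_\cC\prod_{k_v>0}A_v\,(\eta H_v)^{k_v}=\epsilon\int_Z\prod_vH_v^{k_v},
\end{equation*}
where $\epsilon$ is $\eta^{\sum k_v}$ times the product of the fiber degrees of the $A_v$.
\end{proof}

\subsection{Diophantine sets}\label{diophantine}

By the theorem of Davis-Putnam-Robinson-Matiyasevich \cite{matiyasevich}, for every recursively enumerable $\cS\subset\bZ$ there is an integer polynomial $p$ such that $d\in\cS$ if and only if $p(d,\cdot\,)$ has an integer zero.

Introduce a new unknown for each step in the evaluation of $p$, and express products through $2ab=(a+b)^2-a^2-b^2$. We obtain an integer $s$, a finite set $\cL$ of integer linear forms in $y,x_1,\ldots,x_s$, and a set $\cQ\subset[s]\times[s]$ with the following property. Put $\cL_d=\cL\cup\{x_1-dy\}$. Then $d\in\cS$ if and only if there is an $a\in\bZ^s$ with
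\begin{equation}\label{system}
\ell(1,a)=0\ \text{ for all }\ell\in\cL_d,\qquad a_j=a_i^2\ \text{ for all }(i,j)\in\cQ.
\end{equation}

\section{Auxiliary computations}\label{aux}

\subsection{Divisors on configuration spaces of an elliptic curve}\label{config}

For $S\subset[N]$ with $|S|\ge2$, let $\delta_S$ be the boundary divisor of $\barM_{1,N}$ on which the points indexed by $S$ lie on a rational tail. For an elliptic curve $E$, let $X_N(E)$ be the fiber of $\barM_{1,N}\to\barM_{1,1}$ over $[E]:\Spec(\bC)\to\barM_{1,1}$. It is a smooth projective variety with a birational morphism to $E^{N-1}$. We write $z_1=0,z_2,\ldots,z_N\in E$ for the positions of the marked points.

We regard the $\delta_S$ as formal variables. A homogeneous polynomial in them is \textit{fiberwise nef} if it is nef on $X_N(E)$ for every $E$. Since $\lambda$ is a positive multiple of the class of a general fiber, we have:
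\begin{equation}\label{fiberwise}
\text{if $P$ is fiberwise nef, then $\lambda P$ is nef on $\barM_{1,N}$.}
\end{equation}

The forms $(z_i-z_j)^2$ for $i<j$ are a basis of the space of quadratic forms in $z_2,\ldots,z_N$. Define a linear map $Q\mapsto[Q]$ on this space by
\begin{equation*}
[(z_i-z_j)^2]=\sum_{S\ni i,j}\delta_S.
\end{equation*}
On $X_N(E)$, this class is the pullback of the origin under $z_i-z_j$. (Up to a scalar and a multiple of $\lambda$, it is pulled back from the pointed $d$-elliptic locus of \cite[\S3.2]{lian}.) By the theorem of the cube, $[\ell^2]$ is numerically the pullback of the origin under $\ell$, for every integer linear form $\ell$. By continuity, $[Q]$ is fiberwise nef for every positive semidefinite real form $Q$.

Now let $y,x_1,\ldots,x_s$ be distinct coordinates among $z_2,\ldots,z_N$. Remembering only the origin and the points $y,x_i$ gives a morphism from $X_N(E)$ to $X_3(E)$, which is the blowup of $E^2$ at the origin. Let $e_i$ be the pullback of the exceptional curve, that is, the sum of the $\delta_S$ with $S$ containing these three points. Put
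\begin{equation*}
U=[y^2],\qquad B_i=[x_iy],\qquad A_i=[x_i^2+y^2]-e_i.
\end{equation*}

\begin{lem}\label{farey}
For every $k\in\bZ$, the class $L_{i,k}=A_i-(2k+1)B_i+k(k+1)U$ is fiberwise nef.
\end{lem}

\begin{proof}
We may work on $X_3(E)$, with exceptional curve $e$. Put $u=x_i-ky$. Then
\begin{equation*}
2L_{i,k}=[u^2]+[y^2]+[(u-y)^2]-2e=C_1+C_2+C_3+e,
\end{equation*}
where the $C_j$ are the strict transforms of the kernels of $u$, $y$, and $u-y$. Any two of these kernels meet only at the origin, and do so transversely. The $C_j$ are thus disjoint, with $C_j^2=-1$ and $C_j\cdot e=1$. The divisor on the right has degree 0 on each $C_j$ and degree 2 on $e$. It is effective and non-negative on its own components, so it is nef.
\end{proof}

\subsection{Positive functionals}\label{functionals}

Let $V$ be the real span of the $e_i$ and of the $[Q]$, where $Q$ runs over the quadratic forms in $y,x_1,\ldots,x_s$. A linear functional $\phi:V\to\bR$ is \textit{positive} if it is non-negative on fiberwise nef elements.

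\begin{lem}\label{moments}
Let $\phi$ be positive. Then the matrices
\begin{equation*}
\begin{pmatrix}\phi(A_i)&\phi(B_i)\\ \phi(B_i)&\phi(U)\end{pmatrix},\qquad
\begin{pmatrix}\phi[x_i^2]&\phi[x_ix_j]\\ \phi[x_ix_j]&\phi[x_j^2]\end{pmatrix}
\end{equation*}
are positive semidefinite. Suppose further that $\phi(U)=1$, and put $\mu_i=\phi(B_i)$ and $\sigma_i=\phi(A_i)-\mu_i^2$. Then:
\begin{enumerate}[(a)]
\item $\phi[\ell^2]\ge\ell(1,\mu)^2$ for every real linear form $\ell(y,x)$;
\item $\dist(\mu_i,\bZ)\le2\sigma_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The bilinear form $(\ell_1,\ell_2)\mapsto\phi[\ell_1\ell_2]$ is positive semidefinite. This gives the claim on the second matrix, and (a) is the Cauchy-Schwarz inequality for $\ell$ and $y$.

If $\phi(U)=1$, then Lemma \ref{farey} with $k=\lfloor\mu_i\rfloor$ gives
\begin{equation*}
\sigma_i\ge(\mu_i-k)(k+1-\mu_i)\ge\tfrac12\dist(\mu_i,\bZ).
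\end{equation*}
This is (b), and it shows that the first matrix is semidefinite whenever $\phi(U)>0$. If $\phi(U)=0$, then $\phi(B_i)=0$ by Cauchy-Schwarz, and $\phi(A_i)=\phi(L_{i,0})\ge0$.
\end{proof}

One should think of $\mu_i$ and $\sigma_i$ as the mean and variance of an integer-valued random variable. The constant variables arise as follows. For $a\in\bZ^s$, consider the curve $E\to E^{s+1}$ given by $y\mapsto(y,a_1y,\ldots,a_sy)$. Its lift to each of the $s$ blowups $X_3(E)$ meets the exceptional curve once, transversely. Taking degrees on $E$ thus gives a functional $\phi_a$ with $\phi_a[Q]=Q(1,a)$ and $\phi_a(e_i)=1$. In particular,
\begin{equation}\label{point_functional}
\phi_a(U)=1,\qquad\phi_a(B_i)=a_i,\qquad\phi_a(A_i)=a_i^2.
\end{equation}

\subsection{A consequence of the Hodge index theorem}

\begin{lem}\label{hodge}
Let $H,H',v,v'$ be real divisor classes on an integral projective surface, such that $H\pm v$ and $H'\pm v'$ are nef. Put $\beta=H\cdot H'$ and $\epsilon=H^2+H'^2$. If $\beta=0$, then $v\cdot v'=0$. If $\beta>0$, then
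\begin{equation*}
\left|v\cdot v'-\frac{(v\cdot H')(H\cdot v')}{\beta}\right|\le4\epsilon.
\end{equation*}
\end{lem}

\begin{proof}
The case $\beta=0$ follows from \eqref{domination}. Otherwise, put
\begin{equation*}
u=v-\frac{v\cdot H'}{\beta}H,\qquad u'=v'-\frac{H\cdot v'}{\beta}H'.
\end{equation*}
Then $u\cdot H'=u'\cdot H=0$, and the quantity to be bounded is $|u\cdot u'|$. Both fractions have absolute value at most 1, so $2H\pm u$ and $2H'\pm u'$ are nef. With $h=H+H'$, we get from \eqref{domination} that
\begin{equation*}
|u^2|+|u'^2|\le4\epsilon,\qquad|(u\pm u')\cdot h|\le2\epsilon.
\end{equation*}
We have $h^2=\epsilon+2\beta>0$. The Hodge index theorem, applied on a resolution, gives $(u\pm u')^2\le4\epsilon^2/h^2\le4\epsilon$. Hence $\pm2u\cdot u'\le8\epsilon$.
\end{proof}

\section{Nef classes on $\barM_{1,N}$}\label{genus1}

Fix a recursively enumerable set $\cS$, with $s,\cL_d,\cQ$ as in \S\ref{diophantine}. In this section, we prove:

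\begin{prop}\label{genus1_prop}
Let $r\ge2$ and $N\ge2s+r+1$. There is a homogeneous polynomial $P_d$ of degree $r$ in the $\delta_S$, whose coefficients are rational polynomials of degree at most 2 in $d$, such that for $d\in\bZ$, the class $\lambda P_d$ is nef on $\barM_{1,N}$ if and only if $d\notin\cS$.
\end{prop}

Choose distinct coordinates $y,x_1,\ldots,x_s$, $y',x'_1,\ldots,x'_s$, $u_1,\ldots,u_{r-2}$ among $z_2,\ldots,z_N$. The primed coordinates give a second copy $V'$ of the space $V$. We mark its elements with primes.

\subsection{Encoding the equations}

Choose a rational number $0<\eta\le1/10$ such that, in each form of $\cL_d$, the absolute values of the coefficients of $x_1,\ldots,x_s$ sum to at most $1/\eta$. This condition does not involve $d$. In $V\otimes V'$, define
\begin{align*}
T_i&=A_iU'-2B_iB'_i+UA'_i,\\
R_{ij}&=A_i[x_i'^2]-2B_i[x'_ix'_j]+U[x_j'^2],\\
R'_{ij}&=[x_i^2]A'_i-2[x_ix_j]B'_i+[x_j^2]U',
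\end{align*}
and
\begin{equation*}
f_d=\sum_{i=1}^sT_i+\sum_{\ell\in\cL_d}[\ell^2]U'+\sum_{(i,j)\in\cQ}(R_{ij}+R'_{ij})-\eta^2UU'.
\end{equation*}

\begin{lem}\label{encoding}
If $a$ solves \eqref{system}, then $(\phi_a\otimes\phi_a)(f_d)=-\eta^2$. Conversely, if $(\phi\otimes\phi')(f_d)<0$ for some positive functionals $\phi,\phi'$, then $d\in\cS$.
\end{lem}

\begin{proof}
By \eqref{point_functional}, the functional $\phi_a\otimes\phi_a$ sends $T_i$ to 0, sends $[\ell^2]U'$ to $\ell(1,a)^2$, and sends both $R_{ij}$ and $R'_{ij}$ to $(a_i^2-a_j)^2$. This gives the first claim.

For the converse, note that $\phi\otimes\phi'$ is non-negative on every term of $f_d$ except the last. Indeed, by Lemma \ref{moments}, its value on each of $T_i,R_{ij},R'_{ij}$ is the trace of a product of two positive semidefinite matrices. Hence $\phi(U)$ and $\phi'(U')$ are positive, and we rescale so that both equal 1. Each of the non-negative terms then has value less than $\eta^2$.

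In the notation of Lemma \ref{moments}, the value on $T_i$ is $\sigma_i+\sigma'_i+(\mu_i-\mu'_i)^2$. Thus
\begin{equation*}
\sigma_i,\sigma'_i<\eta^2,\qquad|\mu_i-\mu'_i|<\eta.
\end{equation*}
By Lemma \ref{moments}(b), there is a single integer $a_i$ with
\begin{equation*}
|\mu_i-a_i|\le2\sigma_i,\qquad|\mu'_i-a_i|\le2\sigma'_i.
\end{equation*}
We claim that $a$ solves \eqref{system}. For $\ell\in\cL_d$, Lemma \ref{moments}(a) gives $|\ell(1,\mu)|<\eta$. By the choice of $\eta$, we get $|\ell(1,a)|<3\eta$, so this integer is zero.

Now let $(i,j)\in\cQ$. The value on $R_{ij}$ is
\begin{equation*}
\sigma_i\,\phi'[x_i'^2]+\phi'[(\mu_ix'_i-x'_j)^2]\ge\sigma_i\mu_i'^2+(\mu_i\mu'_i-\mu'_j)^2.
\end{equation*}
Therefore $|\mu_i\mu'_i-\mu'_j|<\eta$, and $\sigma_i|\mu'_i|=\sqrt{\sigma_i}\sqrt{\sigma_i\mu_i'^2}<\eta^2$. In the same way, $R'_{ij}$ gives $\sigma'_i|\mu_i|<\eta^2$. It follows that
\begin{align*}
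|\mu_i\mu'_i-a_i^2|&\le|\mu_i-a_i||\mu'_i|+|a_i||\mu'_i-a_i|\\
&\le2\sigma_i|\mu'_i|+2\sigma'_i(|\mu_i|+1)<6\eta^2.
\end{align*}
Hence $|a_i^2-a_j|<6\eta^2+\eta+2\eta^2<1$, and $a_j=a_i^2$.
\end{proof}

\subsection{Construction of the classes}

The space $V$ is spanned by the $L_{i,0}$ and by the $[\ell^2]$ with $\ell$ integral. Choose a basis $\{v_p\}$ among these elements, and put $H=\sum_p v_p$. Then $H\pm v_p$ is fiberwise nef for every $p$. Define $v'_q$ and $H'$ in $V'$ likewise.

Write $f_d=\sum f_{pq}(d)\,v_pv'_q$. The coefficients are polynomials of degree at most 2 in $d$, so there is an integer $K$ with $4\sum|f_{pq}(d)|\le K(1+d^2)$ for all $d$. Regarding $f_d$ as a quadratic polynomial in the $\delta_S$, put
\begin{equation*}
G_d=f_d+K(1+d^2)(H^2+H'^2),\qquad P_d=G_d\cdot[u_1^2]\cdots[u_{r-2}^2].
\end{equation*}

\begin{proof}[Proof of Proposition \ref{genus1_prop}]
Suppose first that $d\notin\cS$. By \eqref{fiberwise}, it suffices to show that $G_d\cdot Z\ge0$ for every integral surface $Z\subset X_N(E)$. Let $\beta=HH'\cdot Z$. If $\beta=0$, then $f_d\cdot Z=0$ by Lemma \ref{hodge}, and we are done. Otherwise,
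\begin{equation*}
\phi(v)=\frac{vH'\cdot Z}{\beta},\qquad\phi'(v')=Hv'\cdot Z
\end{equation*}
are positive functionals on $V$ and $V'$. Applying Lemma \ref{hodge} to each pair $v_p,v'_q$, and then Lemma \ref{encoding}, we find
\begin{equation*}
G_d\cdot Z\ge(\phi\otimes\phi')(f_d)\ge0.
\end{equation*}

Now suppose that $d\in\cS$, and let $a$ solve \eqref{system}. Let $Y_a\cong E^r$ be the subvariety of $E^{N-1}$ on which $y,y',u_1,\ldots,u_{r-2}$ are free, $x_i=a_iy$, $x'_i=a_iy'$, and the other coordinates vanish. Let $Z\subset X_N(E)$ be a subvariety mapping generically finitely onto $Y_a$.

The $i$-th forgetful map $Z\to X_3(E)$ factors through $y:Z\to E$, because it does so where $y\neq0$. Each $v\in V$ therefore restricts on $Z$ to the pullback under $y$ of a class of degree $\phi_a(v)$. The same holds for $V'$ and $y'$. In particular, $H^2$ and $H'^2$ are numerically trivial on $Z$, and
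\begin{equation*}
P_d\cdot Z=\deg(Z/Y_a)\cdot(\phi_a\otimes\phi_a)(f_d)<0.
\end{equation*}
Finally, the $Y_a$ form a family over $\cM_{1,1}$. Choose an $(r+1)$-dimensional subvariety $W\subset\barM_{1,N}$ dominating this family. Every component of a general fiber of $W$ over $\barM_{1,1}$ is a subvariety $Z$ as above, so $\lambda P_d\cdot W<0$.
\end{proof}

\section{Nef classes on $\barM_g$}\label{unpointed}

We now replace some or all of the marked points by tails. Fix $r\ge1$ and integers $w_1,\ldots,w_N\ge0$, not all zero, and write $w_S=\sum_{i\in S}w_i$. Put
\begin{equation*}
I=\{i:w_i=0\},\qquad J=\{i:w_i>0\},\qquad t=|J|,\qquad g=1+w_{[N]}.
\end{equation*}
We work on $\barM_{g,I}$, the moduli space of curves with points marked by $I$. The main case is $I=\emptyset$. We assume:
\begin{enumerate}
\item[(W1)] the numbers $w_S$, for $S\subset J$, differ pairwise by at least 2;
\item[(W2)] $3w_i-3\ge r+1$ for all $i\in J$.
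\end{enumerate}

For $S\subset[N]$ with $|S|\ge2$, say that a separating node has \textit{type $S$} if one of its sides has genus $w_S$ and carries the markings $S\cap I$. Let $D_S$ be the corresponding boundary divisor class on $\barM_{g,I}$. If $P$ is a homogeneous real polynomial of degree $r$ in the $\delta_S$, let $P(D)$ be the result of substituting $D_S$ for $\delta_S$. Let $\|P\|$ be the sum of the absolute values of the coefficients of $P$.

Put
\begin{equation*}
m=1+\sum_{i\in J}(3w_i-3)=3g-3t-2,
\end{equation*}
and let $\rho$ be the partition of $m+r$ whose parts are $r+1$ and the $3w_i-3$, for $i\in J$. A partition $\nu$ of $m+r$ \textit{refines} $\rho$ if its parts can be sorted into groups whose sums are the parts of $\rho$. Define the nef class
\begin{equation*}
F=\sum_{\nu\text{ not refining }\rho}\kappa_\nu\in A^{m+r}(\barM_{g,I}).
\end{equation*}

\begin{thm}\label{transfer}
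There is a constant $C$ such that the following hold for every $P$ as above.
\begin{enumerate}[(a)]
\item If $\lambda P$ is nef on $\barM_{1,N}$, then $\lambda^mP(D)+MF$ is nef on $\barM_{g,I}$ for all $M\ge C\|P\|$.
\item If $\lambda P$ is not nef on $\barM_{1,N}$, then $\lambda^mP(D)+MF$ is not nef for any $M\in\bR$.
\end{enumerate}
\end{thm}

Let $\Gamma$ be a stable graph for $\barM_{g,I}$. By \eqref{restriction}, the class $\xi_\Gamma^*(\lambda^mP(D))$ expands as a linear combination of terms
\begin{equation}\label{term}
\Big(\prod_v\lambda_v^{b_v}\Big)\,D_{S_1,v(1)}\cdots D_{S_r,v(r)},\qquad\sum_vb_v=m.
\end{equation}
Let $k_v\ge b_v$ be the number of factors of \eqref{term} at the vertex $v$. The non-zero $k_v$ form a partition of $m+r$. We call the term \textit{principal} if this partition refines $\rho$, and we treat the two kinds of terms separately.

\subsection{Classification of dual graphs}\label{classification}

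\begin{defn}
The graph $\Gamma$ is \textit{standard} if it is a tree having one vertex $v_0$ of genus 1, one vertex $v_i$ of genus $w_i$ for each $i\in J$, and no other vertices of positive genus.
\end{defn}

By (W1), the $w_i$ with $i\in J$ are distinct and at least 2, so these vertices are determined by their genera.

\begin{lem}\label{classification_lemma}
Suppose that \eqref{term} is principal and non-zero. Then $\Gamma$ is standard, $b_{v_0}=1$, and $b_{v_i}=k_{v_i}=3w_i-3$ for all $i\in J$.
\end{lem}

\begin{proof}
Call a vertex \textit{large} if its genus is at least 2. Let $p$ be the number of large vertices, and $q$ the number of vertices of genus 1. By \S\ref{positivity},
\begin{equation}\label{count1}
m\le q+\sum_{v\text{ large}}b_v\le q+\sum_{v\text{ large}}(3g_v-3)\le3g-3p-2q.
\end{equation}
Since $m=3g-3t-2$, this says that $2q\le3(t-p)+2$. In particular, $p\le t$.

Now sort the non-zero $k_v$ into groups according to $\rho$. The large vertices meet at most $p$ groups. By (W2), the $t$ largest parts of $\rho$ are the $3w_i-3$; each is at least 3, and they sum to $m-1$. Hence
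\begin{equation}\label{count2}
m-q\le\sum_{v\text{ large}}b_v\le\sum_{v\text{ large}}k_v\le m-1-3(t-p),
\end{equation}
so that $q\ge1+3(t-p)$. The two bounds on $q$ force $p=t$ and $q=1$. Equality therefore holds throughout \eqref{count1} and \eqref{count2}.

Equality in \eqref{count1} shows that $\sum g_v=g$, so $\Gamma$ is a tree. It also shows that $b_v=1$ at the genus 1 vertex, and that $b_v=3g_v-3$ at the large vertices. Equality in \eqref{count2} shows that $k_v=b_v$ at the large vertices, and that these $t$ vertices fill $t$ distinct groups, of the largest possible sizes. The numbers $3g_v-3$, for $v$ large, are thus the numbers $3w_i-3$ in some order.
\end{proof}

\subsection{Contribution from the principal terms}

Let $\Gamma$ be standard. Form a stable graph $\Gamma'$ of genus 1 with $N$ legs by replacing each $v_i$, for $i\in J$, with a genus 0 vertex carrying the additional leg $i$. If $v_i$ is univalent, we instead delete it and turn its edge into the leg $i$. Fix a point in the moduli space of each new vertex. Forgetting the factors at the $v_i$, for $i\in J$, and gluing along $\Gamma'$ then defines a morphism
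\begin{equation*}
\iota_\Gamma:\barM_\Gamma\to\barM_{1,N}.
\end{equation*}

\begin{prop}\label{principal}
The sum of the principal terms of $\xi_\Gamma^*(\lambda^mP(D))$ is zero unless $\Gamma$ is standard, in which case it is
\begin{equation*}
\frac{m!}{\prod_{i\in J}(3w_i-3)!}\cdot\prod_{i\in J}\lambda_{v_i}^{3w_i-3}\cdot\iota_\Gamma^*(\lambda P).
\end{equation*}
\end{prop}

\begin{proof}
By Lemma \ref{classification_lemma}, we may assume that $\Gamma$ is standard. The non-zero principal terms then have $\lambda$-part $\lambda_{v_0}\prod_{i\in J}\lambda_{v_i}^{3w_i-3}$, and all of their factors $D_{S,v}$ lie at vertices of genus at most 1. Conversely, every term of this form is principal. As $\iota_\Gamma^*\lambda=\lambda_{v_0}$, it remains to prove that
\begin{equation}\label{matching}
\sum_{g_v\le1}D_{S,v}=\iota_\Gamma^*\delta_S.
\end{equation}

For an edge $e$ of a standard graph, let $S(e)\subset[N]$ index the legs and the vertices $v_i$ that $e$ separates from $v_0$. The two sides of $e$ have genera $w_{S(e)}$ and $1+w_{[N]\setminus S(e)}$. By (W1), the second number is not of the form $w_S$, and the first determines $S(e)\cap J$. So $e$ has type $S$ if and only if $S(e)=S$.

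By stability, the edges with $|S(e)|\le1$ are exactly those leading to a univalent $v_i$ with $i\in J$. All other edges persist in $\Gamma'$, where they cut off a rational tail with markings $S(e)$. Thus $e$ has type $S$ in $\Gamma$ exactly when it gives a node of type $\delta_S$ in $\Gamma'$.

The same applies to the new edge created by a separating degeneration at a vertex of genus at most 1, since the degenerate graph is again standard. The description of the classes $D_v$ in \S\ref{strata} now gives \eqref{matching}.
\end{proof}

\subsection{Contribution from the remaining terms}

\begin{prop}\label{remaining}
Let $R_\Gamma(P)$ be the sum of the non-principal terms of $\xi_\Gamma^*(\lambda^mP(D))$. There is a constant $C_\Gamma$, independent of $P$, such that
\begin{equation*}
\left|\int_ZR_\Gamma(P)\right|\le C_\Gamma\|P\|\int_Z\xi_\Gamma^*F
\end{equation*}
for every subvariety $Z\subset\barM_\Gamma$ of dimension $m+r$ which meets the interior.
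\end{prop}

\begin{proof}
Choose ample classes $H_v$ such that $H_v\pm\lambda_v$ and all $H_v\pm D_{S,v}$ are nef. By \eqref{domination}, the integral of \eqref{term} over $Z$ has absolute value at most $\int_Z\prod H_v^{k_v}$. By Lemma \ref{kappa_lemma}, this is at most a constant times $\int_Z\xi_\Gamma^*\kappa_\nu$, where $\nu$ is the partition of the term.

For a non-principal term, $\kappa_\nu$ is a summand of $F$, and the other summands are nef. There are finitely many terms, and their coefficients are bounded by a constant times $\|P\|$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{transfer}]
Let $C$ be the maximum of the $C_\Gamma$ over the finitely many stable graphs.

For (a), it suffices to integrate over a subvariety $Z\subset\barM_\Gamma$ meeting the interior. By Proposition \ref{principal}, the principal terms sum either to zero or to a positive multiple of the product of a nef class with nef divisors. Their contribution is thus non-negative. By Proposition \ref{remaining}, the other terms are dominated by $MF$.

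For (b), choose a subvariety $W\subset\barM_{1,N}$ of dimension $r+1$ with $\lambda P\cdot W<0$. For each $i\in J$, choose a prime divisor $W_i\subset\barM_{w_i,1}$ dominating $\barM_{w_i}$. Let $\Gamma$ be the standard graph in which all legs and all of the $v_i$, for $i\in J$, are attached directly to $v_0$. Put
\begin{equation*}
Z=W\times\prod_{i\in J}W_i\subset\barM_\Gamma.
\end{equation*}
The dimensions of the factors are the parts of $\rho$. By \eqref{restriction}, the integral of $\kappa_\nu$ over $Z$ vanishes unless $\nu$ refines $\rho$, so $\int_Z\xi_\Gamma^*F=0$. For the same reason of dimension, only principal terms \eqref{term} contribute on $Z$.

Here $\iota_\Gamma$ is the projection to $\barM_{1,N}$. By Proposition \ref{principal}, the integral of $\lambda^mP(D)+MF$ over $Z$ is therefore a positive multiple of
\begin{equation*}
\int_W\lambda P\cdot\prod_{i\in J}\int_{W_i}\lambda^{3w_i-3}<0.\qedhere
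\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Let $s$ be as in \S\ref{diophantine}, and put $c_0=6s+10$. Given $c\ge c_0$, choose $r\in\{2,3,4\}$ such that $N=(c+r+1)/3$ is an integer. Then $N\ge2s+r+1$, so Proposition \ref{genus1_prop} provides polynomials $P_d$.

Let $g\ge2^{N+2}$. Put $w_i=2^{i+1}$ for $i<N$, and $w_N=g-1-\sum_{i<N}w_i\ge2^{N+1}$. Each weight exceeds the sum of its predecessors by at least 4, so (W1) and (W2) hold. We have $I=\emptyset$ and
\begin{equation*}
m+r=3g-3N-2+r=3g-3-c.
\end{equation*}
Choose an integer $M$ with $C\|P_d\|\le M(1+d^2)$ for all $d$. The class
\begin{equation*}
\lambda^mP_d(D)+M(1+d^2)F
\end{equation*}
has the form $\alpha_0+d\alpha_1+d^2\alpha_2$. By Theorem \ref{transfer}, it is nef if and only if $\lambda P_d$ is, that is, if and only if $d\notin\cS$.
\end{proof}

\begin{rem}
We have not computed $M$, and Theorem \ref{undecidable} does not require it. Once $\cS$ and $g$ are fixed, $\alpha_0,\alpha_1,\alpha_2$ are three fixed classes, and an algorithm for nefness on $\barM_g$ would decide membership in $\cS$.
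\end{rem}

\section{Variants}\label{variants}

\subsection{Marked points}

\begin{proof}[Proof of Theorem \ref{pointed_thm}]
Forgetful maps are surjective, so the statement for $(g,n)$ implies the statement for $(g,n+1)$. By Theorem \ref{main_thm}, only finitely many genera remain, and it suffices to treat one value of $n$ for each of them.

Let $r=2$ and $N=2s+3$. For $g=1$, apply Proposition \ref{genus1_prop}. For $g\ge3$, take $w_1=g-1$ and $w_2=\cdots=w_N=0$. Conditions (W1) and (W2) hold because $w_1\ge2$. By Theorem \ref{transfer}, the classes $\lambda^mP_d(D)+M(1+d^2)F$ on $\barM_{g,N-1}$ have the required property for $M$ large.
\end{proof}

\subsection{Cycles of codimension 7}

Three tails already suffice to detect the set of integers.

\begin{proof}[Proof of Theorem \ref{semialg_thm}]
Take $N=3$ and $r=1$, and use the notation of \S\ref{aux} with $s=1$. For real numbers $\tau$ and $\epsilon>0$, put
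\begin{equation*}
P_{\tau,\epsilon}=A_1-2\tau B_1+(\tau^2-\epsilon)U.
\end{equation*}
If $\tau\in\bZ$, then $\phi_\tau(P_{\tau,\epsilon})=-\epsilon$. Hence $\lambda P_{\tau,\epsilon}$ is negative on the surface in $\barM_{1,3}$ swept out by the strict transforms of the curves $x_1=\tau y$.

Suppose that $\tau\notin\bZ$, and let $\phi$ be a positive functional. If $\phi(U)=0$, then $\phi(P_{\tau,\epsilon})=\phi(A_1)\ge0$. If $\phi(U)=1$, then Lemma \ref{moments} gives
\begin{equation*}
\phi(P_{\tau,\epsilon})\ge\tfrac12\dist(\mu_1,\bZ)+(\mu_1-\tau)^2-\epsilon,
\end{equation*}
which is non-negative for all $\mu_1$ once $\epsilon$ is small in terms of $\tau$. Every curve in $X_3(E)$ defines a positive functional, so $P_{\tau,\epsilon}$ is then fiberwise nef.

For $g\ge15$, the weights $(2,4,g-7)$ satisfy (W1) and (W2), and $m+r=3g-10$. Theorem \ref{transfer} gives
\begin{equation*}
\bR\setminus\bZ=\{\tau:\lambda^mP_{\tau,\epsilon}(D)+MF\text{ is nef for some }\epsilon>0\text{ and some }M\}.
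\end{equation*}
Suppose that the pseudoeffective cone of $(3g-10)$-cycles on $\barM_g$ were semialgebraic. By the Tarski-Seidenberg theorem, its dual cone and the set on the right would be semialgebraic as well. But $\bR\setminus\bZ$ has infinitely many connected components.
\end{proof}

\begin{thebibliography}{DELV11}

\bibitem[ACG11]{acg} E. Arbarello, M. Cornalba, and P. Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[BS08]{bs} T. Bauer and C. Schulz, \emph{Seshadri constants on the self-product of an elliptic curve}, J. Algebra \textbf{320} (2008).

\bibitem[Bir17]{birkar} C. Birkar, \emph{The augmented base locus of real divisors over arbitrary fields}, Math. Ann. \textbf{368} (2017).

\bibitem[CC14]{cc14} D. Chen and I. Coskun, \emph{Extremal effective divisors on $\barM_{1,n}$}, Math. Ann. \textbf{359} (2014).

\bibitem[CC15]{cc15} D. Chen and I. Coskun, \emph{Extremal higher codimension cycles on moduli spaces of curves}, Proc. Lond. Math. Soc. \textbf{111} (2015).

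\bibitem[DELV11]{delv} O. Debarre, L. Ein, R. Lazarsfeld, and C. Voisin, \emph{Pseudoeffective and nef classes on abelian varieties}, Compos. Math. \textbf{147} (2011).

\bibitem[FM25]{fm} M. Fedorchuk and A. Mellit, \emph{Symmetric and non-symmetric F-conjectures are equivalent}, preprint, 2025.

\bibitem[GGI26]{ggi} L. Garc\'ia, F. Greer, and A. Iribar L\'opez, \emph{Symplectic Noether-Lefschetz modularity}, arXiv:2611.37860.

\bibitem[GKM02]{gkm} A. Gibney, S. Keel, and I. Morrison, \emph{Towards the ample cone of $\overline{M}_{g,n}$}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[HN11]{hn} H. Hatami and S. Norine, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[HS]{hs} \emph{The Heine-Shephard problem}, preprint, arXiv:2612.47584.

\bibitem[Kee99]{keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

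\bibitem[Lia20]{lian} C. Lian, \emph{$d$-elliptic loci in genus 2 and 3}, arXiv:2004.06768.

\bibitem[Mat93]{matiyasevich} Yu. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem[Mul17]{mullane_cycles} S. Mullane, \emph{On the effective cone of higher codimension cycles in $\barM_{g,n}$}, arXiv:1710.09044.

\bibitem[Mul20]{mullane_div} S. Mullane, \emph{Non-polyhedral effective cones from the moduli space of curves}, arXiv:2001.08204.

\bibitem[Nak00]{nakamaye} M. Nakamaye, \emph{Stable base loci of linear series}, Math. Ann. \textbf{318} (2000).

\bibitem[Poo09]{poonen} B. Poonen, \emph{Automorphisms mapping a point into a subvariety}, arXiv:0902.3571.

\bibitem[Yao26]{yao} H. Yao, \emph{Cohomological modularity of Noether-Lefschetz cycles on $\mathcal{A}_g(N)$}, arXiv:2611.37619.

\bibitem[Yas21]{yasuda} T. Yasuda, \emph{The isomorphism problem of projective schemes and related algorithmic problems}, arXiv:2107.09277.

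\end{thebibliography}

\end{document}
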